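# Phase forms and separation of variables on arbitrary Kähler–Poisson manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karabegov proved that a pseudo-Kähler manifold carries a unique star product with separation of variables with any prescribed phase form. We remove the nondegeneracy hypothesis. The phase form must then be corrected by an explicit series built from the Kähler–Ricci flow and the Bernoulli numbers, and this correction cannot be omitted. In particular, every smooth Kähler–Poisson manifold carries a canonical star product with separation of variables. This answers a question of Karabegov.

## 1. Introduction

Let $M$ be a complex manifold of dimension $m$. A *Kähler–Poisson (KP) tensor* is a smooth tensor $G=g^{\bar lk}\,\bar\partial_l\otimes\partial_k$ whose antisymmetrization is Poisson. Equivalently, the fields $H^l=g^{\bar lk}\partial_k$ commute with each other, and so do the fields $\bar H^k=g^{\bar lk}\bar\partial_l$. If $G$ is also Hermitian, $(M,G)$ is a *Kähler–Poisson manifold*.

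A star product $f*h=fh+\sum_{n\ge1}\nu^nC_n(f,h)$ with unit $1$ has *separation of variables* if each $C_n$ differentiates $f$ only in antiholomorphic directions and $h$ only in holomorphic ones. It *quantizes* $G$ if $C_1=G$. Its Berezin transform $I$ is defined by $I(ab)=b*a$ for local holomorphic $a$ and antiholomorphic $b$. The *dual* product is the one with Berezin transform $I^{-1}$. We omit the customary factor $i$ in $(1,1)$-forms.

### Previous results

For nondegenerate $G$, existence is due to Karabegov [K96] and Bordemann–Waldmann [BW]. These products are classified by formal closed $(1,1)$-forms $\Theta$ [K96]. If $\tilde\Theta$ classifies the dual product, the *phase form* is $\frac12(\Theta-\tilde\Theta)$. The main theorem of [K15] states that every formal closed $(1,1)$-form $\nu^{-1}\omega+\cdots$, with $\omega$ pseudo-Kähler, is the phase form of exactly one product.

For degenerate $G$, Kontsevich's theorem [Ko] does not give separation of variables, and existence is stated as an open problem in [K10] and [K13]. The best general result I know gives a product through order $\nu^3$ [K02]. That paper also asks for a covariant construction to all orders. Products to all orders were known in special cases, notably for certain tensors vanishing on a Levi-nondegenerate hypersurface [E, LTW, K06, K10] and for examples on Grassmannians [K10].

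### New results

Let $(M,G)$ be any Kähler–Poisson manifold, and let $M^\circ$ be the dense open set where the rank of $G$ is locally constant. The symplectic leaves in $M^\circ$ are pseudo-Kähler, with leafwise form $\omega=G^{-1}$.

Let $\Omega(M,G)$ be the set of series $\varpi=\nu^{-1}\omega+\varpi_0+\nu\varpi_1+\cdots$ of smooth closed leafwise $(1,1)$-forms on $M^\circ$ whose inverse $\varpi^{-1}=\nu G+\cdots$ extends smoothly to $M$. It contains $\nu^{-1}\omega+\lambda$ for every power series $\lambda$ of closed $(1,1)$-forms on $M$.

Given $\varpi$, let $P$ be the top nonzero exterior power of the bivector $\nu^{-1}\varpi^{-1}$, and let $\mathrm{vol}$ be the volume form of a holomorphic chart. The leafwise modular form $\mu$ (cf. [ELW]) is defined by
$$\mathcal L_Z(P\otimes\mathrm{vol})=\mu(Z)\,P\otimes \mathrm{vol}.$$
The closed leafwise $(1,1)$-form $\rho=d\mu^{0,1}$ is independent of the chart, and it is the Ricci form when $G$ is nondegenerate (see §3). Starting from $(\varpi,\rho)$, solve the twisted Kähler–Ricci flow
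$$\partial_s\varpi(s)=-\rho(s),\qquad \partial_s\rho(s)=\partial\bar\partial\operatorname{tr}_{\varpi(s)}\rho(s)\tag{1}$$
along the leaves, as a formal series in $s$. With $\frac z2\coth\frac z2=\sum_j B_{2j}z^{2j}/(2j)!$, put
$$\mathcal B\varpi=\sum_{j\ge0}\frac{B_{2j}}{(2j)!}\,\partial_s^{2j}\varpi(s)\Big|_{s=0}=\varpi-\tfrac1{12}\,\partial\bar\partial\operatorname{tr}_\varpi\rho+\cdots.\tag{2}$$
The $j$-th term is $\nu^{2j-1}$ times an expression in $\nu\varpi$. So the sum converges $\nu$-adically, and $\mathcal B$ is the identity plus a strictly triangular map.

**Theorem 1.** *Let $(M,G)$ be a Kähler–Poisson manifold and let $\varpi\in\Omega(M,G)$. There is a unique star product with separation of variables on all of $M$ that quantizes $G$, differentiates only along the leaves on $M^\circ$, and has leafwise phase form $\mathcal B\varpi$. Distinct $\varpi$ give distinct products.*

*In particular, taking $\varpi=\nu^{-1}\omega$, every Kähler–Poisson manifold has a canonical star product with separation of variables.*

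For nondegenerate $G$, the map $\mathcal B$ is a bijection of $\Omega(M,G)$. In that case Theorem 1 is equivalent to the theorem of [K15], which we use as an input.

The construction needs neither reality nor a fixed foliation.

**Theorem 2.** *Every complex formal KP tensor $\Pi=\nu G_0+\nu^2G_1+\cdots$ determines a star product $*_\Pi$ with separation of variables that quantizes $G_0$. The construction commutes with local biholomorphisms and with changes of the formal parameter. The dual of $*_\Pi$ is $*_{-\Pi}$.*

**Proposition 3.** *Theorem 1 becomes false if $\frac z2\coth\frac z2$ is replaced by any other even series with constant term $1$. In particular, it is false with $\varpi$ in place of $\mathcal B\varpi$.*

We do not claim that every degenerate star product arises in this way, or that the coefficients are polynomial in the jets of $G$.

The proof defines the product by rational formulas (§3). We show that these are compatible with drops of rank (§4) and have no poles on formal power series (§5). A valuation argument then gives smoothness (§6). The idea of regularizing a Poisson tensor by a symplectic Lie algebroid comes from [NT, LTW]; here we construct one separately for each valuation.

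## 2. The nondegenerate case

Write $x,y$ for $z,\bar z$, in dimension $r$. Let $\Theta=\partial\bar\partial\Phi$ with $\Phi=\nu^{-1}\Phi_{-1}+\Phi_0+\cdots$. Suppose $g_{k\bar l}=\partial_k\bar\partial_l\Phi_{-1}$ has inverse $G$, and put $\mathbf g=\det(g_{k\bar l})$. We use three known facts.

* **(K1)** [K96] In the product classified by $\Theta$, left multiplication by $\partial_k\Phi$ is $\partial_k+\partial_k\Phi$. The left multiplications are exactly the formal differential operators in the $\partial_k$ that commute with all $\bar\partial_l+\bar\partial_l\Phi$.
* **(K2)** [K15, §2 and Theorem 1] We have $\Theta+\tilde\Theta=\partial\bar\partial(\log\mathbf g+\varkappa)$, where $\varkappa=\sum_{j\ge1}\nu^j\varkappa_j$ is independent of coordinates. The map sending $\Theta$ to its phase form is bijective.
* **(K3)** The functions $\varkappa_n$ and the coefficients of $C_n$ are universal polynomials over $\mathbb Q$ in $G$ and the jets of $\Theta$. Adding $\nu^j\beta$ to $\Theta$, with $j\geq0$, changes the product by $-\nu^{j+2}G\beta G+O(\nu^{j+3})$. Both statements also hold with the phase form in place of $\Theta$. This follows from the graph formula of [Ga] and the recursion proving [K15, Theorem 1].

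A *differential ring* will be a commutative $\mathbb Q$-algebra with commuting derivations $\partial_k,\bar\partial_l$. Vector fields, forms and differential operators over it are formal expressions in these symbols. By (K3), associativity, duality, coordinate independence and the identities above are polynomial identities in jets. Real jets are Zariski dense, so the identities hold over differential rings.

The description of left multiplications also persists. Indeed, an operator in the $\partial_k$ that commutes with all $\bar\partial_l+\bar\partial_l\Phi$ has a lowest $\nu$-coefficient of order zero. It is therefore determined by its value on $1$.

A differential field $K$ has a *Taylor embedding*
$$K\to K[[x,y]],\qquad f\mapsto\sum\frac{\partial^\alpha\bar\partial^\beta f}{\alpha!\,\beta!}x^\alpha y^\beta,$$
which turns the derivations into $\partial/\partial x,\partial/\partial y$. Throughout, $\Bbbk$ is a field of characteristic zero. Logarithms of invertible power series are taken after dividing by the constant term.

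The following observation is a variant of the extension criterion of [K10].

**(K4)** *Let $\Lambda_i=f_i+O(\nu)$, $1\le i\le r$, be left multiplications, with $(\bar\partial_lf_i)$ invertible. Then they determine the product. If they and $(\bar\partial_lf_i)^{-1}$ are defined over a differential subring, so is the product.*

To see this, write $\Lambda^\alpha1=f^\alpha+\sum_{j\ge1}\nu^jh_j$. Then
$$C_n(f^\alpha,\cdot)=[\nu^n]\Lambda^\alpha-\sum_{j=1}^nC_{n-j}(h_j,\cdot).$$
Rewrite the $\bar\partial_l$ in terms of the derivations dual to the $\bar\partial f_i$. The coefficients of $C_n$ are then recovered triangularly from its values on the monomials $f^\alpha$, and we induct on $n$.

Let $\omega,\rho$ be closed $(1,1)$-forms with $\omega$ nondegenerate, and run (1) from $(\omega,\rho)$. Denote by $*_{\omega,\rho}$ the product with phase form
$$\sum_{j\ge0}\frac{B_{2j}}{(2j)!}\,\nu^{2j-1}\partial_s^{2j}\omega(s)\Big|_{s=0}.\tag{3}$$
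This is (2) for the initial data $(\nu^{-1}\omega,\rho)$.

A *Darboux frame* consists of $(1,0)$-fields $e_1,\dots,e_r$ and $(0,1)$-fields $e_{\bar1},\dots,e_{\bar r}$ with $G=\sum e_{\bar i}\otimes e_i$. Let $a,b,c$ run over all $2r$ indices, and write $[e_a,e_b]=\sum\gamma_{ab}^ce_c$.

**Lemma 4.** *Over a differential field, each operator $C_n$ of $*_{\omega,\rho}$ is a finite sum of terms $p\cdot e_{a_1}\cdots e_{a_i}\otimes e_{b_1}\cdots e_{b_j}$. Each $p$ is a universal polynomial over $\mathbb Q$ in the $\gamma^c_{ab}$, the $\rho(e_a,e_b)$, and their iterated $e$-derivatives. Analogous formulas give the $C_n$ and $\varkappa_n$ of a classifying form in terms of its frame components.*

*Proof.* Apply the Taylor embedding and work at the origin. By triangularity, there are unique coordinates $x'^i(x)$ such that $e_1^{\alpha_1}\cdots e_r^{\alpha_r}x'^i(0)$ is $1$ when the monomial is $e_i$, and $0$ otherwise. Define $y'^i(y)$ likewise.

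Any word in the $e_a$ can be reordered using the bracket relations, and the $e_{\bar j}$ kill $x'^i$. So every iterated $e$-derivative of $x'^i$ at $0$ is a universal polynomial of the stated kind. The same holds for $y'^i$.

The new coordinate fields are obtained from the frame by inverting $(e_jx'^i)$ and $(e_{\bar j}y'^i)$, which equal the identity at $0$. Hence all coordinate derivatives at $0$ of functions, and of the given forms, have universal polynomial expressions in the frame. Now apply (K3) in the new coordinates. ∎

The next lemma shows why the phase form is the right parameter for degenerations.

**Lemma 5.** *Let $(\omega,\rho)$ be as above on the formal polydisc $\Sigma$ with ring $R=\Bbbk[[x,y]]$. Let $(E,\omega_E)$ be a symplectic vector space over $\Bbbk$. Let $E\otimes R=E'\oplus E''$ be a Lagrangian splitting, with $E'$ stable under $\partial/\partial x$ and $E''$ stable under $\partial/\partial y$.*

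*On the formal neighbourhood of $0$ in $\Sigma\times E$, take $\langle\partial_x\rangle\oplus E'$ and $\langle\partial_y\rangle\oplus E''$ as the $(1,0)$ and $(0,1)$ distributions. Then $*_{\omega+\omega_E,\rho}$ restricts on $R[[\nu]]$ to $*_{\omega,\rho}$.*

*Proof.* Choose linear coordinates with $\omega_E=dq\wedge dp$ such that $E''=\{q+\sigma p=0\}$ and $E'=\{q+\sigma'p=0\}$. Here $\sigma=\sigma(x)$ and $\sigma'=\sigma'(y)$ are symmetric matrices, and $\sigma-\sigma'$ is invertible.

Put $\zeta=q+\sigma p$ and $\zeta'=q+\sigma'p$. Then $(x,\zeta)$ are holomorphic coordinates and $(y,\zeta')$ are antiholomorphic coordinates. Set
$$Q=\tfrac12(\zeta-\zeta')^T(\sigma-\sigma')^{-1}(\zeta-\zeta'),\qquad \Xi_\nu=\nu^{-1}Q-\tfrac12\log\det(\sigma-\sigma').$$
We have $\partial Q=p\,dq+\frac12d(p^T\sigma p)$, so $\partial\bar\partial Q=\omega_E$. In the new coordinates,
$$\partial_\zeta Q=p,\qquad\partial_\zeta^2Q=(\sigma-\sigma')^{-1},\qquad\partial_{x^i}Q=-\tfrac12p^T(\partial_i\sigma)p.$$
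These give the classical heat equations
$$\mathcal D_ie^{\Xi_\nu}=0,\qquad \mathcal D_i=\nu\partial_{x^i}+\tfrac{\nu^2}2\,\partial_\zeta^T(\partial_i\sigma)\,\partial_\zeta .$$

Let $\Phi$ be a classifying potential of $*_{\omega,\rho}$, and let $\hat*$ have potential $\hat\Phi=\Phi+\Xi_\nu$. Apply Lemma 4 in a frame invariant under translations of $E$. It shows that $R[[\nu]]$ is a subalgebra for $\hat*$ and contains $\hat\varkappa$. The operator $e^{-\hat\Phi}\mathcal D_ie^{\hat\Phi}$ is a left multiplication, and it acts on $R[[\nu]]$ as $\nu(\partial_i+\partial_i\Phi)$. By (K4), $\hat*$ restricts to $*_{\omega,\rho}$.

Since $\hat{\mathbf g}=\pm\mathbf g/\det(\sigma-\sigma')$, (K2) shows that the dual of $\hat*$ has a potential $\Psi+\Xi_{-\nu}$ with $\Psi$ a function on $\Sigma$. By the same argument, this dual restricts to the product with potential $\Psi$. Berezin transforms commute with restriction, so $\Psi$ is a potential of the dual of $*_{\omega,\rho}$.

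The phase form of $\hat*$ is therefore
$$\tfrac12\partial\bar\partial(\Phi-\Psi)+\nu^{-1}\omega_E,$$
because the determinants cancel. The flow (1) on $\Sigma\times E$ is $(\omega(s)+\omega_E,\rho(s))$. Hence $\hat*=*_{\omega+\omega_E,\rho}$. ∎

## 3. The product over a differential field

Let $G$ be an $m\times m$ KP tensor of rank $r$ over a differential field $K$. Let $\mathcal F'$ and $\mathcal F''$ be the $K$-spans of the $H^l$ and of the $\bar H^k$. The KP identities give
$$[H^l,\bar H^k]=(\partial_pg^{\bar lk})\bar H^p-(\bar\partial_qg^{\bar lk})H^q.\tag{4}$$
Thus $\mathcal F'$, $\mathcal F''$ and $\mathcal F=\mathcal F'\oplus\mathcal F''$ are closed under brackets.

Choose a nonzero $r\times r$ minor $D$, with columns $\mathcal I$ and rows $\mathcal J$. There are unique bases of $\mathcal F'$ and $\mathcal F''$ of the form
$$X_i=\partial_i+\sum_{k\notin\mathcal I}X_i^k\partial_k\quad(i\in\mathcal I),\qquad Y_j=\bar\partial_j+\sum_{l\notin\mathcal J}Y_j^l\bar\partial_l\quad(j\in\mathcal J).$$
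They commute, since their brackets lie in $\mathcal F$ and have no $\mathcal I$ or $\mathcal J$ components. Moreover,
$$G=\sum_{i\in\mathcal I,\,j\in\mathcal J}g^{\bar ji}Y_j\otimes X_i.$$
So $G$ is a nondegenerate KP tensor for the derivations $X,Y$. Its inverse $\omega$ is a closed form on $\mathcal F$.

The modular form is $\mu(Z)=ZD/D+\operatorname{div}Z$ for $Z=X_i,Y_j$. It is closed because these fields commute. Hence $\rho=d\mu^{0,1}$ is a closed $(1,1)$-form on $\mathcal F$. If $r=m$, it equals $-\partial\bar\partial\log\mathbf g$. In a Darboux frame of $\mathcal F$,
$$\mu(e_a)=\operatorname{div}e_a+\sum_b\gamma_{ab}^b.\tag{5}$$

Define $C_n[G]$ to be the operators of $*_{\omega,\rho}$, formed with $X,Y$ and expanded in $\partial,\bar\partial$. For $r=0$, put $D=1$ and $C_n[0]=0$ for $n\geq1$. These operators define a star product with separation of variables, and $C_1[G]=G$.

By Lemma 4, the product does not depend on the minor. For power series it is also independent of holomorphic coordinates. Indeed, a coordinate change alters $\mu^{0,1}$ by the differential of the logarithm of the antiholomorphic Jacobian, so it fixes $\rho$.

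For a nonzero constant $c$, the tensor $cG$ has the same $\rho$, and its flow is $c^{-1}\omega(cs)$. From (3) we get
$$C_n[cG]=c^nC_n[G],\qquad\text{and the products of $G$ and $-G$ are dual.}\tag{6}$$

From now on, **$F(G)$ denotes one fixed coefficient of one operator $C_n[G]$.** By construction,
$$D^jF(G)=N(G)\qquad\text{whenever $G$ has rank $r$ and }D\ne0.\tag{7}$$
Here the exponent $j$ and the differential polynomial $N$ over $\mathbb Q$ depend only on $F$ and the position of the minor. In particular, $F$ commutes with embeddings of differential fields.

## 4. Drops of rank

Let $v$ be a valuation on $K$ whose ring $W$ contains $\mathbb Q$ and is stable under the derivations. Let $G$ have entries in $W$. Its Smith normal form is
$$G=\sum_{i=1}^r\lambda_i\,V_{\bar i}\otimes V_i,\qquad 0\neq\lambda_i\in W,$$
where the $V_a$ form a basis of $\mathcal F\cap W^{2m}$ and extend to a basis of $W^{2m}$. Normalize every unit $\lambda_i$ to $1$. Put $\lambda_{\bar i}=\lambda_i$ and $n_a=v(\lambda_a)$.

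Write $[V_a,V_b]=\sum\eta_{ab}^cV_c$, so that $\eta^c_{ab}\in W$. The $W$-span of the $H^l,\bar H^k$ has basis $\lambda_aV_a$, and it is closed under brackets by (4). Hence
$$v(\eta_{ab}^c)\ge\max(0,\;n_c-n_a-n_b)\qquad\text{for }c\notin\{a,b\}.\tag{8}$$

Adjoin the $\sqrt{\lambda_i}$ and extend $v$. Then $e_a=\sqrt{\lambda_a}\,V_a$ is a Darboux frame, and
$$[e_a,e_b]=\sum_c\frac{\sqrt{\lambda_a}\sqrt{\lambda_b}}{\sqrt{\lambda_c}}\,\eta_{ab}^c\,e_c+\frac{e_a\lambda_b}{2\lambda_b}\,e_b-\frac{e_b\lambda_a}{2\lambda_a}\,e_a,\tag{9}$$
$$\operatorname{div}e_a=\sqrt{\lambda_a}\operatorname{div}V_a+\frac{e_a\lambda_a}{2\lambda_a}.\tag{10}$$
By (8), the coefficient of $e_c$ in the first sum of (9) has valuation at least $\frac12|n_c-n_a-n_b|$. For $c\in\{a,b\}$, the same bound follows from $\eta_{ab}^c\in W$.

Call $v$ *monotone* if $v(\delta f)\ge v(f)$ for all $f$ and each $\delta\in\{\partial_k,\bar\partial_l\}$. The residue field is then a differential field.

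**Proposition 6.** *If $v$ is monotone, then $F(G)\in W$. Its residue is $F(G_{\rm red})$, where $G_{\rm red}$ is the residue of $G$.*

*Proof.* First, monotonicity survives adjoining a square root $\sqrt\lambda$. It holds for $f$ and $h\sqrt\lambda$ with $f,h\in K$. It therefore holds for their sum whenever the valuation of the sum is the minimum of their valuations. Otherwise $f-h\sqrt\lambda$ has that minimal valuation, and we take logarithmic derivatives in
$$f+h\sqrt\lambda=(f^2-h^2\lambda)/(f-h\sqrt\lambda).$$

Now (9) and (10) give
$$v(\gamma_{ab}^c)\ge\tfrac12|n_c-n_a-n_b|,\qquad v(\operatorname{div}e_a)\ge\tfrac12n_a.$$
So $F(G)\in W$, by (5) and Lemma 4.

Pass to the residue field $\Bbbk$ of the extension. Call an index $a$ *large* if $n_a=0$ and *small* otherwise. The small $e_a$ reduce to zero, and the large ones reduce to a Darboux frame of $G_{\rm red}$. A residue of $\gamma_{ab}^c$ can be nonzero only if $n_c=n_a+n_b$.

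Closedness of $\omega$ reads
$$\sum_{\rm cyclic}\omega([e_a,e_b],e_c)=0.\tag{11}$$
Suppose $a,b$ are small and $n_c=n_a+n_b$. Two of the three terms of (11) then reduce to zero, so the third does too. Thus every $\gamma_{ab}^c$ with $a,b$ small reduces to zero.

Apply the Taylor embedding of $\Bbbk$ along the fields $X,Y$ of $G_{\rm red}$. This gives a formal polydisc $\Sigma$. Consider the trivial bundle on $\Sigma$ with a symplectic basis labelled by the small indices. The residues of $\gamma^c_{ab}$, with $a$ large and $b,c$ small, define a connection on it. The connection is flat by the Jacobi identity and symplectic by (11). Identify the bundle with $\Sigma\times E$ using flat sections.

The unbarred and barred basis vectors span Lagrangian subbundles $E'$ and $E''$. They satisfy the hypotheses of Lemma 5 because $\mathcal F'$ and $\mathcal F''$ are involutive. The horizontal lifts of the large $e_a$, together with the small basis vectors viewed as vertical fields, form a Darboux frame on $\Sigma\times E$. Its structure functions are exactly the residues of the $\gamma_{ab}^c$.

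For small $a$, (5) reduces to zero. For large $a$, the small indices contribute to (5) the trace of an infinitesimal symplectic transformation, which is zero. So the residues of the components of $\rho$ are the components of the pullback of $\rho(G_{\rm red})$.

Words containing a small letter reduce to zero, and on $\Sigma\times E$ they kill functions on $\Sigma$. By Lemma 4, the residue of $C_n[G]$ is therefore the restriction to functions on $\Sigma$ of the corresponding operator on $\Sigma\times E$. By Lemma 5, this is $C_n[G_{\rm red}]$. ∎

## 5. Absence of poles

We first treat the one type of degeneration for which the Bernoulli numbers are needed.

**Lemma 7.** *Let $G$ be an $r\times r$ KP tensor over $R=\Bbbk[[x,y]]$. Suppose $D=\det G$ vanishes at $0$, while $\partial D(0)\neq0$ and $\bar\partial D(0)\ne0$. Let $\omega=G^{-1}$ and $\rho=\partial\bar\partial(\log D+\ell)$ with $\ell\in R$. Then $*_{\omega,\rho}$ has coefficients in $R$.*

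*Proof.* **Step 1: a normal form.** Write $\omega=\beta/D$, where $\beta$ is given by the adjugate of $G$. Since $dD(0)\neq0$, we have $\beta(0)\ne0$. Closedness gives $\partial D\wedge\beta\equiv\bar\partial D\wedge\beta\equiv0 \pmod D$. Hence $\beta\equiv c\,\partial D\wedge\bar\partial D$ for a unit $c$.

Thus $\omega$ has a logarithmic pole on the smooth hypersurface $Z=\{D=0\}$, with closed residue
$$c\,\bar\partial D|_Z=-c\,\partial D|_Z.$$
The $y^l$ are part of a coordinate system on $Z$, and so are the $x^k$. The primitive of the residue that vanishes at $0$ therefore equals both $b(y)$ and $-a(x)$, for series with $da(0),db(0)\neq0$.

Change coordinates so that $x^1=a$ and $y^1=b$. Then $t=x^1+y^1$ defines $Z$, and $\omega-dx^1\wedge dy^1/t$ is regular. So
$$\omega=\partial\bar\partial(t\log t-t+\chi),\qquad\chi\in R,$$
and we may assume $\partial_1\chi(0)=0$. Note that $t\mathbf g$ is a unit. The relation $G\omega=1$ and its transpose give
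$$g^{\bar l1},\,g^{\bar1k}\in tR,\qquad g^{\bar11}\equiv t\pmod{t^2}.\tag{12}$$

**Step 2: Stirling potentials give regular products.** Work in $R[t^{-1},\log t]$. Define
$$S_\nu=\frac{\partial_t}{e^{\nu\partial_t}-1}(t\log t-t),\qquad S^{\rm odd}=\sum_j\frac{B_{2j}}{(2j)!}\nu^{2j-1}\partial_t^{2j}(t\log t-t).$$
Then $S_\nu(t+\nu)-S_\nu(t)=\log t$ and $S_{\pm\nu}=\pm S^{\rm odd}-\frac12\log t$.

Let $\Phi=S_\nu+\phi$ with $\phi\in\nu^{-1}\chi+R[[\nu]]$. By (K1), the following operators are left multiplications:
$$\Lambda_1=e^{-\Phi}e^{\nu\partial_1}e^{\Phi}=t\,\exp\!\big(e^{\nu\partial_1}\phi-\phi\big)\,e^{\nu\partial_1},\qquad\Lambda_i=\nu(\partial_i+\partial_i\phi)\quad(i\ge2).$$
They are defined over $R$, with leading terms $f_1=te^{\partial_1\chi}$ and $f_i=\partial_i\chi$. The determinant $\det(\bar\partial_lf_i)=f_1\mathbf g$ is a unit. By (K4), the product with potential $\Phi$ is defined over $R$. The same holds after replacing $\nu$ by $-\nu$.

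**Step 3: the flow.** The flow (1) is solved by $\omega(s)=\partial\bar\partial\,U(s)$, where
$$\partial_sU=\log\det(\partial_k\bar\partial_lU)-\ell.$$
Substitute $U=(t-s)\log(t-s)-(t-s)+\chi(s)$. The equation becomes
$$\partial_s\chi(s)=\log\!\big((t-s)\det(\partial_k\bar\partial_lU)\big)-\ell .$$
The argument of the logarithm is a polynomial in $t-s$ and the second derivatives of $\chi(s)$. It is a unit at $s=0$. Hence $\chi(s)\in R[[s]]$, and the phase form (3) has a potential in $S^{\rm odd}+\nu^{-1}\chi+R[[\nu]]$.

**Step 4: $\varkappa$ is regular.** By Step 3 and (K2), the product $*_{\omega,\rho}$ and its dual have potentials
$$S_\nu+\phi+\tfrac12\varkappa,\qquad S_{-\nu}+\psi+\tfrac12\varkappa,$$
where $\phi,-\psi\in\nu^{-1}\chi+R[[\nu]]$. By (K3), each $\varkappa_j$ lies in $R[t^{-1}]$.

Suppose $\varkappa_j$ is the first coefficient with a pole, of order $n\ge1$. Delete the terms of $\varkappa$ of order at least $j$ from both potentials. By Step 2, the resulting Berezin transforms $I'$ and $I''$ are defined over $R$. By (K3), the original transforms are
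$$I'-\tfrac12\nu^{j+2}A+O(\nu^{j+3}),\qquad I''-\tfrac12\nu^{j+2}A+O(\nu^{j+3}),$$
where $A=(G\,\partial\bar\partial\varkappa_j\,G)^{\bar lk}\partial_k\bar\partial_l$. Their product is $1$, so $A=[\nu^{j+2}]I'I''$ is regular.

But by (12), the coefficient of $\partial_1\bar\partial_1$ in $A$ is $n(n+1)\varkappa_j$ plus terms of pole order less than $n$. This is a contradiction. So $\varkappa\in R[[\nu]]$, and Step 2 finishes the proof. ∎

Write $\xi=(x,y,u)$, where $u$ is an extra variable killed by all $\partial_k,\bar\partial_l$.

**Proposition 8.** *If $G$ is a KP tensor over $\Bbbk[[\xi]]$, then $F(G)\in\Bbbk[[\xi]]$.*

*Proof.* This ring is factorial. It suffices to show that $F(G)$ lies in the localization $W$ at each prime element $t$. The ring $W$ is stable under the derivations, so (8)–(10) apply with $\lambda_a=t^{n_a}$. If all $n_a$ vanish, apply (5) and Lemma 4 to the frame $V_a$. Assume some $n_a$ is positive.

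For $a\notin\{i,\bar i\}$, the equation $d\omega(V_a,V_i,V_{\bar i})=0$ gives
$$V_a(t^{-n_i})\in t^{-n_i}W+t^{-n_a}W.$$
Consequently,
$$n_a\le1\le n_i,\quad a\notin\{i,\bar i\}\quad\Longrightarrow\quad V_at\in tW.\tag{13}$$

*Case 1: $V_at\in tW$ whenever $n_a\le1$.* Put $W'=W[\sqrt t]$. Then $e_at\in tW'$ for every $a$, so the $e_a$ preserve $W'$. By (9) and (10), all $\gamma^c_{ab}$ and $\operatorname{div}e_a$ lie in $W'$. By (5) and Lemma 4, $F(G)\in W'\cap K=W$.

Outside Case 1, (13) forces $(n_1,\dots,n_r)=(1,0,\dots,0)$ after renumbering. It also gives $V_at\in tW$ for $a\ne1,\bar1$. Two cases remain.

*Case 2: exactly one of $V_1t$ and $V_{\bar1}t$ is a unit.* By symmetry, suppose it is $V_1t$. Then $tV_1$ and the other $V_a$ form a Darboux frame. This frame is a basis of
$$\{Z\in\mathcal F\cap W^{2m}:Zt\in tW\},$$
which is closed under brackets. So (5) and Lemma 4 again give $F(G)\in W$.

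*Case 3: both are units.* Choose $\mathcal I,\mathcal J$ so that the corresponding minors of $(V_i)$ and $(V_{\bar i})$ are units. Then $X,Y$ form a basis of $\mathcal F\cap W^{2m}$, and $D$ is $t$ times a unit.

Take the Taylor embedding along $X,Y$ and reduce its coefficients modulo $t$. This gives a homomorphism $W\to R=(W/tW)[[x',y']]$. It sends units to units. It sends $t$ to a series vanishing at $0$ whose $\partial$ and $\bar\partial$ are both nonzero there. Hence it is injective, and an element of $K$ lies in $W$ exactly when its image lies in $R$.

The divergences of $X,Y$ define a closed form over $R$, which we write as $d\ell$. Then $\rho=\partial\bar\partial(\log D+\ell)$, and Lemma 7 applies. ∎

## 6. From power series to smooth functions

Proposition 8 assigns a formal series to each point of $M$. We must show that these are the Taylor series of a smooth function, even where minors of $G$ vanish to infinite order. The situation resembles Joris's theorem [J] that $f$ is smooth when $f^2$ and $f^3$ are. We use only (7) and Propositions 6 and 8.

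A *semivaluation* on a ring is a map $w$ to $[0,\infty]$ with $w(0)=\infty$, $w(1)=0$, $w(ab)=w(a)+w(b)$ and $w(a+b)\ge\min(w(a),w(b))$.

**Lemma 9.** *Let $G$ be a KP tensor over a differential ring $A$, with all $(r+1)$-minors zero. Let $D$ be an $r$-minor, and let $f\in A$ satisfy $D^jf=N(G)$. Let $(w_i)$ be semivaluations with $w_i(D)<\infty$ and $w_i(\delta a)\ge w_i(a)-1$ for each derivation $\delta\in\{\partial_k,\bar\partial_l\}$.*

*Let $\mathcal U$ be an ultrafilter on the index set. Let $\varphi$ be a differential homomorphism from $A$ to a domain, with kernel $\{a:\lim_{\mathcal U}w_i(a)=\infty\}$. Then $\varphi(f)=F(\varphi G)$.*

*Proof.* Consider the ultrapower of $\mathbb R$ modulo its convex subgroup of bounded elements. Let $v(a)$ be the class of $(w_i(a))$, or $\infty$ if almost all $w_i(a)$ are infinite. Then $v(\delta a)\ge v(a)$.

So $\mathfrak s=v^{-1}(\infty)$ is a differential prime ideal not containing $D$, and $v$ induces a monotone valuation on $\operatorname{Frac}(A/\mathfrak s)$. In that field $f=F(G)$, by (7). The image of $A$ in the residue field is $A/\ker\varphi$. Apply Proposition 6. ∎

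**Lemma 10.** *Let $\mathbb K$ be an algebraically closed field, complete for a nontrivial non-Archimedean absolute value, with valuation ring $\mathbb K^\circ\supset\mathbb Q$. If $G$ is a KP tensor over $\mathbb K^\circ[[\xi]]$, then $F(G)\in\mathbb K^\circ[[\xi]]$.*

*Proof.* For $\varepsilon\in|\mathbb K^\times|$ with $\varepsilon<1$, the series $D$ and $N(G)$ lie in the Tate algebra $T_\varepsilon$ of the polydisc of radius $\varepsilon$. This algebra is Noetherian, its maximal ideals are the points $h$ of the polydisc, and its Gauss norm is multiplicative [BGR, Chapters 5 and 7].

Apply Proposition 8 to each $G(\xi+h)$. It shows that $D^j$ divides $N(G)$ in every completed local ring of $T_\varepsilon$, and hence in $T_\varepsilon$. Taking Gauss norms and letting $\varepsilon\to1$ gives
$$\|F(G)\|=\|N(G)\|/\|D\|^j,$$
where $\|\cdot\|$ is the supremum of the absolute values of the coefficients.

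On $\mathbb K^\circ[[\xi]]$ this norm is multiplicative, being a limit of Gauss norms, and $\|\delta f\|\le\|f\|$. So it defines a monotone valuation on the fraction field. By Proposition 6, the ratio above is at most $1$. ∎

Now let $\mathcal O\supset\mathbb Q$ be any valuation ring with algebraically closed fraction field and maximal ideal $\mathfrak m$. The derivations act trivially on $\mathcal O$. Recall that $\mathfrak p\mathcal O_{\mathfrak p}=\mathfrak p$ for every prime $\mathfrak p$, and that $\operatorname{Frac}(\mathcal O/\mathfrak p)$ is algebraically closed.

For $0\ne c\in\mathfrak m$, define the semivaluation
$$v_c(a)=\sup\{p/q:\ p\geq0,\ q\geq1,\ a^q\in c^p\mathcal O\}.$$
It satisfies $v_c(c)=1$ and $\{v_c>0\}=\sqrt{(c)}$. Let $\mathbb K_c$ be the completion of the fraction field of $\mathcal O/\{v_c=\infty\}$. It satisfies the hypotheses of Lemma 10.

**Lemma 11.** *If $G$ is a KP tensor over $\mathcal O[[\xi]]$, then $F(G)\in\mathcal O[[\xi]]$. Moreover, $F(G)\bmod\mathfrak p=F(G\bmod\mathfrak p)$ for every prime $\mathfrak p$ of $\mathcal O$.*

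*Proof.* By localization, it suffices to treat $\mathfrak p=\mathfrak m$. We induct on the rank $r$, the case $r=0$ being trivial.

Choose an $r$-minor $D$ whose coefficients generate the largest ideal $\mathfrak a$. If $\mathfrak a$ is proper, then $G$ has smaller rank modulo the prime $\sqrt{\mathfrak a}$, and induction applies to $\mathcal O/\sqrt{\mathfrak a}$. It then suffices to prove the lemma for the localization at $\sqrt{\mathfrak a}$. So we may assume $\mathfrak m\subset\sqrt{\mathfrak a}$. By Proposition 8, we may also assume $\mathfrak m\neq0$.

*Integrality.* Call a prime $\mathfrak q$ *good* if $F(G)\in\mathcal O_{\mathfrak q}[[\xi]]$. The zero ideal is good by Proposition 8.

Suppose some coefficient of $F(G)$ equals $1/c$ with $c\in\mathfrak m$. Some coefficient $D_\beta$ of $D$ divides a power of $c$, so no good prime contains $D_\beta$. Order the monomials by degree and then lexicographically. Choose a good $\mathfrak q$ for which the first coefficient $d$ of $D$ outside $\mathfrak q$ occurs as late as possible. This is possible because only finitely many monomials precede $\xi^\beta$.

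Solving (7) recursively modulo $\mathfrak q$ shows that $F(G)\in\mathcal O[1/d][[\xi]]$. In particular, $d\in\mathfrak m$. Now map to $\mathbb K_d[[\xi]]$, where $D$ remains nonzero. By (7) and Lemma 10, every coefficient of $F(G)$ has $v_d\ge0$. So no coefficient has its inverse in $\sqrt{(d)}$, and $\sqrt{(d)}$ is good. This prime contains both $\mathfrak q$ and $d$, contradicting the choice of $\mathfrak q$.

*Reduction.* For $0\ne c\in\mathfrak m$, define the Gauss semivaluation
$$w_c\Big(\sum f_\alpha\xi^\alpha\Big)=\min_\alpha\big(v_c(f_\alpha)+|\alpha|\big).$$
It satisfies $w_c(\delta f)\ge w_c(f)-1$. Also $w_c(D)<\infty$, because $c\in\sqrt{\mathfrak a}$.

The sets $\{c\in\mathfrak m\setminus\{0\}:c\mid a\}$, for $a\in\mathfrak m$, are nonempty and nested. Choose an ultrafilter $\mathcal U$ containing them. Every $a\in\mathfrak m$ has roots of all orders in $\mathfrak m$, so $\lim_{\mathcal U}v_c(a)=\infty$. Hence $\lim_{\mathcal U}w_c(f)=\infty$ exactly when all coefficients of $f$ lie in $\mathfrak m$. Apply Lemma 9 to reduction modulo $\mathfrak m$. ∎

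**Proposition 12.** *Let $U\subset\mathbb C^m$ be open, and let $G$ be a KP tensor over $C^\infty(U)[[u]]$. Let $G_p\in\mathbb C[[\xi]]$ be its Taylor series at $p$. There is an element of $C^\infty(U)[[u]]$ whose Taylor series at every $p$ is $F(G_p)$.*

*Proof.* Fix a power of $u$. For a multi-index $\alpha$ in $(x,y)$, let $f_\alpha(p)$ be the coefficient of that power in $\partial^\alpha F(G_p)|_{x=y=0}$. It suffices to prove
$$f_\alpha(p')-f_\alpha(p)-\sum_{k=1}^{2m} f_{\alpha+1_k}(p)\,h_k=o(|p'-p|),\tag{14}$$
where $h=(p'-p,\overline{p'-p})$. Indeed, each $f_\alpha$ is then differentiable, with derivatives $f_{\alpha+1_k}$.

Suppose (14) fails. Then there are $\epsilon>0$ and $p_i\to p$, with $p_i\neq p$, for which the left side $\Delta_i$ satisfies $|\Delta_i|\ge\epsilon|p_i-p|$. After passing to a subsequence, all $G_{p_i}$ have the same rank $r$ and the same nonzero $r$-minor.

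Choose a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. The field $\Bbbk=\mathbb C^{\mathbb N}/\mathcal U$ is algebraically closed, and its bounded elements form a valuation ring $\mathcal O$. Apply Lemma 9 to the coefficientwise map
$$\varphi:\prod_i\mathbb C[[\xi]]\to\Bbbk[[\xi]],$$
taking for $w_i$ the order of vanishing of the $i$-th component. With $G_*=\varphi((G_{p_i}))$, it gives
$$F(G_*)=\varphi\big((F(G_{p_i}))\big).$$
All derivatives of $G$ are locally bounded, so $G_*$ is defined over $\mathcal O[[\xi]]$.

Let $c\in\mathfrak m$ be the class of $(|p_i-p|)$, and let $h$ be the class of the displacement vectors, with zero $u$-component. By Taylor's theorem, the image of $G_*$ in $\mathbb K_c^\circ[[\xi]]$ is $G_p(\xi+h)$. By Lemma 11 and (7), the image of $F(G_*)$ is
$$F\big(G_p(\xi+h)\big)=F(G_p)(\xi+h).$$
The coefficients of $F(G_p)$ lie in $\mathbb C$, so the class $\Delta$ of $(\Delta_i)$ satisfies $v_c(\Delta)\ge2$. But $|\Delta_i|\ge\epsilon|p_i-p|$ gives $c\in\Delta\mathcal O$, so $v_c(\Delta)\le1$. This is a contradiction. ∎

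## 7. Proofs of the main results

**Proof of Theorem 2.** Put $G(u)=G_0+uG_1+\cdots$. In each chart, Proposition 12 gives bidifferential operators $C_n[G(u)]$ with coefficients in $C^\infty[[u]]$. Their Taylor series at each point are the operators of §3.

Associativity, unitality, separation of variables, coordinate independence and (6) hold for the Taylor series at every point. They therefore hold for the operators themselves, which glue over $M$. Define
$$f*_\Pi h=fh+\sum_{n\ge1}\nu^n\,C_n[G(u)](f,h)\Big|_{u=\nu}.$$
This product quantizes $G_0$, commutes with local biholomorphisms, and has dual $*_{-\Pi}$.

A change of parameter $\nu\mapsto\tau(\nu)$ replaces $G(u)$ by $(\tau(u)/u)\,G(\tau(u))$. By (6) and (7), it replaces $\nu^nC_n[G(u)]|_{u=\nu}$ by $\tau(\nu)^nC_n[G(u)]|_{u=\tau(\nu)}$. This is the asserted compatibility. ∎

**Proof of Theorem 1.** The smooth extension $\Pi$ of $\varpi^{-1}$ satisfies the KP identities on $M^\circ$, hence on $M$. Consider $*_\Pi$.

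Near a point of $M^\circ$ where $G$ has rank $r$, choose a nonvanishing principal $r$-minor of $G$. The tensor $G(u)=\Pi(u)/u$ is tangent to the leaves, and its corresponding minor is invertible. The fields $X,Y$ of §3 are independent of $u$. They restrict to holomorphic and antiholomorphic coordinate fields on each leaf.

Thus $*_\Pi$ differentiates only along the leaves on $M^\circ$. Its leafwise phase form is (3) for $G(u)$, evaluated at $u=\nu$. This is $\mathcal B\varpi$.

Any other such product agrees with $*_\Pi$ on each leaf in $M^\circ$, by (K2). It then agrees with $*_\Pi$ on $M$, by density. Distinct $\varpi$ give distinct products because $\mathcal B$ is triangular. ∎

**Proof of Proposition 3.** Take $M=\mathbb C$, $t=z+\bar z$, $G=t\,\bar\partial\otimes\partial$ and $\varpi=\nu^{-1}\omega$. The flow from $\omega$ is
$$\omega(s)=\frac{dz\wedge d\bar z}{t-s}.$$
Suppose another even series first differs from the Bernoulli series in degree $2j\ge2$. The two phase forms then first differ by a nonzero multiple of $\nu^{2j-1}t^{-2j-1}dz\wedge d\bar z$. By (K3), the operators $C_{2j+1}$ differ by a nonzero multiple of $t^{1-2j}\,\bar\partial\otimes\partial$. The Bernoulli product extends across $t=0$ by Theorem 1, so the other product does not. ∎
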